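\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[capitalize]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\f}{Fr\'echet\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\port}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\im}{im}

\title{Almost-Linear Fr\'echet Distance Approximation\\ through Inherited Surrogates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fast algorithms for the \f distance between two curves of $n$ vertices trade accuracy for speed.
Van der Horst, van Kreveld, Ophelders and Speckmann gave an $\alpha$-approximation in $O((n^2/\alpha)\log n)$ time.
Very recently, Huang, Wang and Zhang reached $O(n^{1+\eps})$ time with a constant factor that is doubly exponential in $1/\eps$.
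We remove one of these exponentials: our deterministic algorithm computes a $2^{O(1/\eps^4)}$-approximation in $O(n^{1+\eps})$ time.
The parameter $\eps$ may decrease with $n$, which gives a $2^{O(\log^{2/5} n)}$-approximation in $n\cdot 2^{O(\log^{9/10} n)}$ time.
The algorithm handles the continuous distance in any fixed dimension, and the discrete distance in any metric space.
In the latter setting we also prove, unconditionally, that an $\alpha$-approximation needs $n^{1+\Omega(1/\alpha^2)}$ distance queries.
Hence no absolute constant factor is possible there in almost-linear time.
\end{abstract}

\section{Introduction}

The \f distance measures how close two curves can stay to each other while both are traversed from start to end.
For curves with $n$ vertices, Alt and Godau~\cite{AG} compute it in $O(n^2\log n)$ time, and Eiter and Mannila~\cite{EM} compute its discrete variant in $O(n^2)$ time.
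Under the Orthogonal Vectors Hypothesis the exponent cannot be lowered~\cite{Bri}, even if we accept any fixed approximation factor below $3$~\cite{BOS}.

The first strongly subquadratic algorithms for general curves had factors that grow with $n$~\cite{BM,CR,CF}.
For the continuous distance, this line of work led to the $O((n^2/\alpha)\log n)$-time $\alpha$-approximation of van der Horst, van Kreveld, Ophelders and Speckmann~\cite{HKOS}, who also obtain $O((n^2/\alpha^3)\log^2 n)$ time in one dimension, for $\alpha\le n^{1/3}$.

Cheng, Huang and Zhang~\cite{CHZ} then achieved a constant factor, $7+\eps$, in strongly subquadratic time.
Liu and Wang~\cite{LW} lowered the factor to $5+\eps$, and van der Horst and Ophelders~\cite{HO} to $3+\eps$, in $\tilde O(n^{5/3})$ time.
For the discrete distance, Katz~\cite{Katz} gives a $2^{O(1/\eps)}$-approximation in $\tilde O(n^{3/2+\eps})$ time.
Closest to our work is the algorithm of Huang, Wang and Zhang~\cite{HWZ}.
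For fixed $\eps$ and fixed dimension it takes $O(n^{1+\eps})$ time, and they bound its factor by
\[
  \exp\bigl(\exp\bigl(O(\eps^{-1}\log(2/\eps))\bigr)\bigr).
\]

\subparagraph*{Results.}
For every integer $1\le k\le(\log n)^{1/10}$ we compute a $2^{O(k^4)}$-approximation in $n^{1+O(1/k)}$ time, deterministically (\cref{thm:main}).
In $O(n^{1+\eps})$ time the factor is thus $\exp(O(\eps^{-4}))$.
Written as a trade-off, an $\alpha$-approximation takes
\[
  n^{1+O(\log^{-1/4}\alpha\,+\,\log^{-1/10}n)}
\]
time, for every $\alpha\in[2,n]$.
The hidden constants are large, so we do not improve on~\cite{HO,Katz} for small factors.

Ideally, one would have a single constant factor that works for all $\eps>0$.
Our algorithm applies to the discrete distance in any metric space given by a distance oracle, and at this level of generality we show that the ideal statement is false: $O(n^{1+\eps})$ queries force a factor $\Omega(\eps^{-1/2})$ (\cref{thm:lower}).
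We do not close the gap between the two bounds, and the lower bound does not apply in fixed dimension.

\section{Preliminaries}

A \emph{curve} with vertices $p_0,\dots,p_{n-1}$ is a function $P$ on $[0,n-1]$ with $P(t)=p_t$ for integers $t$.
We treat two kinds at once.
A \emph{polygonal curve} lies in Euclidean space $\R^d$, for constant $d$, and is linear between integers.
A \emph{step curve} lies in an arbitrary metric space and has $P(x)=p_{\lfloor x\rfloor}$.
We use a real RAM with square roots and rounding, on which evaluating a distance takes constant time.
Logarithms are binary.

\subparagraph*{Matchings.}
A \emph{matching} $\mu$ between parts of $P$ and $Q$ is a polygonal path in their parameter space that is non-decreasing in both coordinates.
Its \emph{cost} is the maximum of $\dist(P(x),Q(y))$ over $(x,y)\in\mu$.
The \f distance $d_F(P,Q)$ is the least cost of a matching from the bottom-left to the top-right corner.
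For step curves this is the discrete \f distance.

We write $\dom\mu$ and $\im\mu$ for the projections of $\mu$ on the first and second axis, and call their lengths the \emph{extents} of $\mu$.
Further, $\mu^{-1}$ is $\mu$ with its coordinates swapped, $\mu|I$ is the part of $\mu$ with $x\in I$, and $\mu(x)$ is the least $y$ with $(x,y)\in\mu$.
Intervals are closed unless written otherwise, and $I^{+\rho}$ is $I$ extended by $\rho$ on both sides.

If $\im\mu=\dom\nu$, then merging the two paths gives a monotone path of triples $(x,y,z)$ that projects onto $\mu$ and onto $\nu$.
Its projection to $(x,z)$ is a \emph{composite} of $\mu$ and $\nu$.
By splitting the paths first, we can make the merge pass through any prescribed monotone sequence of triples with $(x,y)\in\mu$ and $(y,z)\in\nu$.

To \emph{straighten} a matching, we choose points along it, including its ends, such that consecutive points share a cell of the integer grid, and we join them by segments.
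This does not increase the cost.
For polygonal curves that follows from convexity, and for step curves the interior points of a segment represent the same pair of vertices as its start.
We straighten every composite that we compute, so stored matchings have size linear in their extents.

\subparagraph*{Parameters.}
Until \cref{thm:main} we assume $k_0\le k\le(\log n)^{1/10}$ for a large constant $k_0$, and we set
\[
 \Gamma=\lceil n^{1/k^6}\rceil,\quad m=\Gamma^{k^5},\quad K=6k,\quad G=7k^3,\quad Z=\Gamma^{KG},\quad \lambda=\Gamma^{4^{-G-1}}.
\]
Then $\Gamma\ge 2^{(\log n)^{2/5}}\ge2^{k^4}$, so each quantity of size $2^{O(k^3)}\log^{O(1)}n$ below is at most $\Gamma^{1/4}$.
Also $n\le m^k=O(n)$, $\Gamma^{2k}Z\le m$ and $Z^k=m^{42}$.
Our target running time is $nm^{O(1)}$.

\subparagraph*{Orders.}
We control the slope of a matching along with its cost.
Let $\lambda_e=\lambda^{4^e}$ and $b_e=\Gamma^{2e+1}$, and note that $\lambda_G=\Gamma^{1/4}$.
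A matching \emph{has order $e$} if its cost is at most $4^e$ and the extents $u,v$ of each of its subpaths satisfy
\[
  u\le\lambda_e v+b_e\qquad\text{and}\qquad v\le\lambda_e u+b_e .
\]
Order $e$ implies every larger order, and it passes to subpaths and inverses.

\begin{lemma}\label{lem:order}
Let $e<G$.
A concatenation of at most $\Gamma$ matchings of order $e$ has order $e+1$.
So does a composite of two matchings of order $e$, straightened or not.
\end{lemma}
\begin{proof}
The concatenation has additive term $\Gamma b_e$.
The composite has cost at most $2\cdot4^e$, multiplicative term $\lambda_e^2$ and additive term $(1+\lambda_e)b_e$.
Straightening changes extents by at most $2$, which adds at most $2+2\lambda_e^2$ to the additive term.
\end{proof}

\section{Algorithmic outline}

Like the algorithms in~\cite{CHZ,HO,HWZ,Katz}, we replace subcurves by nearby \emph{surrogates} in order to share computations.
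A subcurve with few matches is cheap to handle.
If it has many matches, then one of them lies in a small set of \emph{anchors}, and we work with that match instead.
This distinction between sparse and dense pieces appears in~\cite{CHZ} and earlier for the edit distance~\cite{CDGKS}.
Our anchors have \emph{ranks}, and become rarer as the rank grows, much like the samples of Thorup and Zwick~\cite{TZ}.

The difficulty is that a surrogate is found by one recursive call and used in a second call, whose threshold must exceed the error of the first.
If that threshold is a single number, the approximation factor is at least squared on each of the $k$ levels of the recursion.

We therefore let the threshold vary along the curve.
The first call makes a large error only at places where it moved to anchors of high rank.
The second call \emph{inherits} the surrogates of these places, so it starts from the high ranks and does not pay to reach them again.
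The threshold at a place is then determined by one rank per level.
There are $k$ levels and fewer than $k$ ranks above zero, and a rank is worth a factor $2^{O(k)}$, for a total of $2^{O(k^3)}$.

Inheritance requires matched subcurves to have comparable lengths.
In \cref{sec:sync} we arrange this, at the price of a factor $2^{O(k^4)}$.
\Cref{sec:inherit} defines the local thresholds and shows how surrogates are inherited.
\Cref{sec:algorithm} gives the recursion.

\section{Synchronizing the curves}\label{sec:sync}

Fix a decision parameter $\delta>0$.
We give each curve a clock that counts its bends, such that the two clocks run at similar speeds along every matching of cost $\delta$.
The number of bends above one fixed size is unstable, so we take a weighted sum over many sizes.
A related use of many sizes underlies the choice of the smoothing parameter in~\cite{HKOS}.

For a polygonal curve, let $\dev(P,I)$ be the supremum, over $x\le y\le z$ in $I$, of the distance from $P(y)$ to the segment $\overline{P(x)P(z)}$.
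For a step curve, let it be the diameter of $P(I)$.
In both cases $\dev$ is monotone in $I$, and it differs by at most $2r$ between subcurves at \f distance $r$.

An \emph{$r$-cut set} is a finite set of parameters, including both ends, such that $\dev(P,[c,c'))\le r$ for consecutive cuts $c,c'$.
It defines a \emph{simplification} $\tilde P$ on the same domain, with $\tilde P=P$ at the cuts.
For a step curve, $\tilde P$ is constant on $[c,c')$.
For a polygonal curve, project $P[c,x]$ onto the segment $\overline{P(c)P(c')}$, and let $\tilde P(x)$ be the projected point farthest along it.
Then $\dist(P(x),\tilde P(x))\le2r$.
Indeed, $P(x)$ is within $r$ of its projection.
Every point of $P[c,x]$ is within $r$ of $\overline{P(c)P(x)}$, so it projects at most $r$ farther than $P(x)$ does.

\begin{lemma}\label{lem:sync}
In $nm^{O(1)}$ time we can compute a value $\delta'=2^{O(k^4)}\delta$ and curves $\hat P,\hat Q$ with at most $\Gamma n$ edges, within \f distance $\delta'$ of $P$ and $Q$ respectively, with the following property.
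If $d_F(P,Q)\le\delta$, then after dividing all distances by $\delta'$, there is a matching of order $0$ between all of $\hat P$ and all of $\hat Q$.
\end{lemma}
\begin{proof}
Let $\beta=\sqrt\lambda$ and $A=2\cdot4^{G+1}k^6$, so that $\beta^{A/k}=m$ and $\beta^A\ge n$.
For $1\le l\le A$, let $l'$ be the largest multiple of $A/k$ smaller than $l$.
Put $\delta_0=\delta$ and $\delta_l=\delta_{l-1}+11\delta_{l'}$.
Then $\delta_A=(1+11A/k)^k\delta=2^{O(k^4)}\delta$.
We take $\delta'=\delta+4\delta_A$.

We construct $\delta_l$-cut sets $C_l$ for $P$, and in the same way for $Q$.
The set $C_0$ consists of all vertices.
For $l\ge1$, let $Y$ be the simplification given by $C_{l'}$.
After a cut $c$, the next cut is the first $c'$ at which
\begin{enumerate}
\item $\dev(Y,[c,c'])\ge\delta_l-4\delta_{l'}$, or
\item $(c,c']$ contains $m^2$ points of $C_{l'}$, or
\item the curve ends.
\end{enumerate}
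The deviations of $Y$ and $P$ differ by at most $4\delta_{l'}$.
Hence $C_l$ is a $\delta_l$-cut set, and pieces of the first type have $\dev(P,[c,c'])>\delta_{l-1}+2\delta$.
Every $(c,c']$ contains a point of $C_{l'}$, so $|C_l|\le n$.

Each cut takes $m^{O(1)}$ time to find, since it depends on $O(m^2)$ edges of $Y$.
For polygonal curves, note that the distance from a point to a segment is convex in the point and quasiconvex in each endpoint.
So we need only try $c$ and the cuts of $C_{l'}$ for $x$ and $y$, and solve quadratic equations for the first suitable $z$ on each edge.

Define the clock $\tau_P(x)=\sum_{l=0}^A\beta^{l-A}\,|C_l\cap(0,x]|$, and likewise $\tau_Q$.
Let $(x,y)$ precede $(x',y')$ on a matching of cost at most $\delta$.
Let $u_l$ and $v_l$ count the cuts with index $l$ of $P$ in $(x,x']$ and of $Q$ in $(y,y']$.
A piece of $Q$ of the first type is matched to an interval $[x_1,x_2]$ of deviation above $\delta_{l-1}$, so $(x_1,x_2]$ contains a cut with index $l-1$.
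Therefore
\[
  v_l\le u_{l-1}+v_{l'}/m^2+2\qquad(1\le l\le A).
\]
Write $u=\tau_P(x')-\tau_P(x)$ and $v=\tau_Q(y')-\tau_Q(y)$.
We sum with the weights $\beta^{l-A}$, using $\beta^{-A}v_0\le1$ and $\beta^{l-l'}\le m$, and get $v\le\beta u+(A/m)v+2A+1$.
As $A/m\le1-1/\beta$, it follows that
\begin{equation}\label{eq:clock}
  v\le\lambda u+\beta(2A+1),\qquad\text{and symmetrically}\qquad u\le\lambda v+\beta(2A+1).
\end{equation}

Finally, let $\tilde P$ be the simplification given by $C_A$, and let $T=\lceil\tau_P(n-1)\rceil\le\Gamma n$.
For integers $0\le t<T$ put $x_t=\min\{x:\tau_P(x)\ge t\}$, and put $x_T=n-1$.
The vertices of $\hat P$ are the points $\tilde P(x_t)$.
Each cut of $C_A$ has weight $1$ and so occurs among the $x_t$.
Thus $\hat P$ and $\tilde P$ have a matching of cost $0$ through the points $(t,x_t)$.
All its points $(t,x)$ satisfy $|t-\tau_P(x)|\le A+2$, because the clock jumps by at most $A+1$.
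We define $\hat Q$ likewise.
Composing these two matchings with the matching of cost $\delta$ gives cost at most $\delta'$.
By~\eqref{eq:clock}, its multiplicative term is $\lambda$ and its additive term is $O(\lambda A)\le\Gamma=b_0$.
\end{proof}

From now on distances are divided by $\delta'$.
Let $s_i=m^i$, $s=s_{k+1}$ and $N=2\Gamma Zs=nm^{O(1)}$.
We combine both curves into one curve $X$ on $[0,N]$.
It traverses $\hat P$ from parameter $s$ on, and $\hat Q$ from parameter $5s$ on.
It moves from the end of $\hat P$ to the start of $\hat Q$ during $[3s,3s+1]$, and is stationary elsewhere.
All matchings in the next two sections are between parts of $X$.

\section{Inheriting surrogates}\label{sec:inherit}

A \emph{level-$i$ block} is an interval $[js_i,(j+1)s_i]$ with $j$ an integer.
Level-$1$ blocks are called \emph{base blocks}.
A \emph{level-$i$ window} is an interval $[jw_i,(j+2)w_i]\subseteq[0,N]$, where $w_i=\Gamma Zs_{i+1}$.
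There are fewer than $t_i=2m^{k-i}$ such windows.
The algorithm will declare some of them to be \emph{anchors of rank $a$}, for $1\le a<k$.

\subsection{Local thresholds}

We maintain one global collection of \emph{surrogates}, which is initially empty and only grows.
Each surrogate is stored at a block of some level $1\le i\le k$, and has an integer \emph{index} and a \emph{rank}.
For a level-$i$ block $B$, let $a_i(B,h)$ be the largest rank of a surrogate at $B$ with index at most $h$, or $0$ if there is none.
For a base block $J$ inside the level-$i$ block $B$, we define
\[
  E_0(J,h)=h,\qquad E_i(J,h)=E_{i-1}\bigl(J,\;h+K\,a_i(B,h)\bigr).
\]
A matching $\mu$ is \emph{$(i,h)$-admissible} if $\mu|J$ has order $E_i(J,h)$ for every base block $J$ that meets $\dom\mu$.
A surrogate of index $h$ and rank $a$ at a level-$i$ block $B$ is a matching $\mu$ such that
\begin{itemize}
\item $\dom\mu\supseteq B^{+\rho_i(h)}$, where $\rho_i(h)=s_i\Gamma^{K(G-h)}\le Zs_i$,
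\item $\mu$ is $(i-1,h+Ka)$-admissible, and
\item $\im\mu$ lies in a level-$i$ anchor of rank $a$.
\end{itemize}
It suffices to keep one surrogate per block, index and rank.

By induction on $i$, we have $E_i(J,h+1)\ge E_i(J,h)+1$, and $E_i(J,h)$ never decreases when surrogates are added.
So an admissible matching stays admissible when $h$ or the collection grows, and stored surrogates stay valid.

We call $h\ge0$ \emph{legal} at level $i$ if $h\le(k-i)Kk+K$.
We only use legal indices.
For those we have, whatever the collection,
\begin{equation}\label{eq:cap}
  E_i(J,h)\le h+iK(k-1)\le k^2K+K<G .
\end{equation}

\begin{lemma}\label{lem:stretch}
If one extent of an admissible matching is at most $L$, where $L\ge s_1$, then the other is at most $\Gamma L/10$.
\end{lemma}
\begin{proof}
The matching has order $G$ over each base block, and $b_G\le s_1/2$.
So it rises by at most $2\lambda_Gs_1$ over a base block, and by at least $s_1/(2\lambda_G)$ whenever it crosses one.
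Its extents thus satisfy $v\le2\lambda_G(u+2s_1)$ and $u\le2\lambda_Gv+2s_1$, and $6\lambda_G\le\Gamma/10$.
\end{proof}

For an interval $V$, the \emph{best rank} at level $i$ and index $h$ is the maximum of $a_i(B,h)$ over the level-$i$ blocks $B$ that meet $V$.
A \emph{best surrogate} is a surrogate that attains it, or the identity matching if the best rank is $0$.

\begin{lemma}\label{lem:best}
Let $|V|\le\rho_i(h)$, and let $a$ be the best rank of $V$ at level $i$ and index $h$.
The best surrogate is defined over all of $V$ and is $(i-1,h+Ka)$-admissible.
Moreover, if $\pi$ is $(i,h)$-admissible, then $\pi|V$ is $(i-1,h+Ka)$-admissible.
\end{lemma}
\begin{proof}
For $a>0$, the surrogate has index at most $h$, so its domain extends by at least $\rho_i(h)$ around a block that meets $V$.
For the last claim, every base block $J$ that meets $V$ has $E_i(J,h)\le E_{i-1}(J,h+Ka)$.
\end{proof}

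\subsection{Transferring surrogates along a matching}

When we move from a subcurve to its surrogate, the thresholds have to move along.
The next lemma achieves this.
Crucially, the index grows by only $2$, independently of the level.

\begin{lemma}\label{lem:transfer}
Let $h+2$ be legal at level $i$.
Let $\mu$ be $(i,h)$-admissible, and let $\mu'$ be a subpath with $(\dom\mu')^{+s_{i+1}}\subseteq\dom\mu$.
In $(|\dom\mu'|+s_i)\,m^{O(1)}$ time we can add surrogates such that the following hold, where $E^{\mathrm{old}}$ refers to the collection beforehand.
\begin{enumerate}
\item If $\mu'$ meets $J\times J'$ for base blocks $J,J'$, then $E_i(J',h+2)\ge E_i^{\mathrm{old}}(J,h)+2$.
\item If $\nu$ was $(i,h)$-admissible beforehand, then every composite of a subpath of $\mu'^{-1}$ and a subpath of $\nu$, straightened or not, is $(i,h+2)$-admissible.
\end{enumerate}
\end{lemma}
We call this operation an \emph{$(i,h)$-transfer along $\mu'$}. It creates no anchors.
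\begin{proof}
We first show that (1) implies (2).
Fix a base block $J'$.
By \cref{lem:stretch}, the part of $\mu'$ with $y\in J'$ lies over at most $\Gamma$ base blocks $J$.
Let $e$ be the largest of their values $E_i^{\mathrm{old}}(J,h)$.
Over $J'$, the composite arises from two paths that are each a concatenation of at most $\Gamma$ matchings of order $e$.
By \cref{lem:order} it has order $e+2$, which is at most $E_i(J',h+2)$ by (1).

We prove (1) by induction. For $i=0$ there is nothing to do.
For $i\ge1$, let $\rho=\rho_i(h+2)\ge s_i$.
We process each level-$i$ block $B'$ that meets $\im\mu'$.
Let $\mu_{B'}$ be the part of $\mu$ with $y\in B'^{+\rho}$, and let $V=(\dom\mu_{B'})^{+s_i}$.
\Cref{lem:stretch} gives $|V|\le\Gamma\rho\le\rho_i(h)<s_{i+1}$.
Since $V$ meets $\dom\mu'$, it lies in the interior of $\dom\mu$.
In particular $\mu_{B'}$ contains neither end of $\mu$, so its image is all of $B'^{+\rho}$.

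Let $a$ and $\nu^*$ be the best rank and surrogate of $V$ at level $i$ and index $h$.
By \cref{lem:best}, both $\nu^*$ and $\mu|V$ are $(i-1,h+Ka)$-admissible.
We perform an $(i-1,h+Ka)$-transfer along the subpath $\mu_{B'}$ of $\mu|V$.
By (2) at level $i-1$, the composite of $\mu_{B'}^{-1}$ and $\nu^*|\dom\mu_{B'}$ is now $(i-1,h+2+Ka)$-admissible.
Its domain is $B'^{+\rho}$, and its image lies in $\im\nu^*$.
If $a>0$, we store it at $B'$ with index $h+2$ and rank $a$.
In either case $a_i(B',h+2)\ge a$.

Suppose that $\mu'$ meets $J\times J'$ with $J'\subseteq B'$.
Then $\mu_{B'}$ meets $J\times J'$ too, and $J$ meets $V$.
Monotonicity and induction give
\[
  E_i^{\mathrm{old}}(J,h)+2\le E_{i-1}^{\mathrm{old}}(J,h+Ka)+2\le E_{i-1}(J',h+Ka+2)\le E_i(J',h+2).
\]

Let $L=|\dom\mu'|$.
There are at most $\Gamma(L+s_i)/s_i$ blocks $B'$.
Each takes at most $\Gamma^2Zs_i$ time, plus a recursive transfer over a domain of length at most $Zs_i$.
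By induction the total is at most $(L+s_i)(\Gamma^4Z)^i\le(L+s_i)m^{43}$, up to a constant factor.
\end{proof}

\section{An almost-linear approximation algorithm}\label{sec:algorithm}

\subsection{Ports and queries}

For a step curve, the \emph{ports} are the integers.
For a polygonal curve, we split every edge of $X$ into the least number of equal parts of length at most $1$, and the ports are the parameters of their endpoints.
We never list all ports.
Only $O(4^G)$ ports per edge lie within distance $4^G$ of a given point, and we generate those when needed.
We write $\port y$ for the largest port that is at most $y$.

A relation $R$ consisting of pairs of ports $y\le y'$ is \emph{planar} if, whenever $(y_1,y_1'),(y_2,y_2')\in R$ with $y_1\le y_2$ and $y_2'\le y_1'$, also $(y_1,y_2'),(y_2,y_1')\in R$.
The composition of two planar relations is planar, since two chains that swap order do so in one of the two steps.
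For a union of intervals $\Omega$, the \emph{restriction} $R|\Omega=\{(y,y')\in R:[y,y']\subseteq\Omega\}$ is planar as well.

A \emph{level-$i$ query} $q$ consists of
\begin{itemize}
\item an interval $U$ that is a union of at most $Z$ blocks of level $i+1$, with $U^{+s_{i+1}}\subseteq[0,N]$,
\item an index $h\le(k-i)Kk$, and
\item a set of level-$i$ windows. For each such window $W$, we call $(q,W)$ a \emph{job}.
\end{itemize}
A \emph{level-$i$ call} receives a list of level-$i$ queries.
A matching $\pi$ is \emph{relevant} to the job $(q,W)$ if $\dom\pi=U^{+s_{i+1}}$, $\im\pi\subseteq W$, and $\pi$ is $(i,h)$-admissible when the call starts.
For each query $q$ and each interval $I=[x,x']\subseteq U$, the call implicitly defines a planar relation $R_q(I)$ with two properties.
\begin{description}
\item[Completeness.] If $(x,y)$ precedes or equals $(x',y')$ on a matching relevant to a job of $q$, then $(\port y,\port{y'})\in R_q(I)$.
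\item[Soundness.] Every $(y,y')\in R_q(I)$ has a \emph{witness}: a matching from $(x,y)$ to $(x',y')$ that is $(i,h+5i+1)$-admissible when the call ends.
\end{description}

\subparagraph*{Level zero.}
We cut $I$ into \emph{strips} at the multiples of $\sigma=\Gamma b_h$, which divides $s_1$.
A strip $[x_1,x_2]$ relates two ports $y\le y'$ if a matching of cost at most $4^h+1$ leads from $(x_1,y)$ to $(x_2,y')$, and $u=x_2-x_1$ and $v=y'-y$ satisfy
\begin{equation}\label{eq:strip}
  u\le\lambda_hv+2b_h\qquad\text{and}\qquad v\le\lambda_hu+2b_h .
\end{equation}
We let $R_q(I)$ be the composition of the relations of the strips.

\begin{lemma}\label{lem:base}
The level-$0$ relations are planar, complete and sound.
\end{lemma}
\begin{proof}
Two matchings that swap order within a strip intersect, so we can exchange their tails.
The two new values of $v$ lie between the old ones, so \eqref{eq:strip} is preserved. This proves planarity.

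A relevant matching has order $h$ in each strip.
If it leads from height $y$ to height $y'$, we prepend a vertical segment from $\port y$ and cap all heights at $\port{y'}$.
This increases the cost by at most $1$ and changes $v$ by at most $1$, which proves completeness.

For soundness, concatenate the matchings of the strips.
Since $2b_h\le(1-1/\lambda)\sigma$, every strip of width $\sigma$ has $\sigma/\lambda_h^2\le v\le\lambda_h^2\sigma$.
A subpath consists of such strips and at most two further parts, whose extents are at most $\lambda_h^2\sigma\le b_{h+1}/2$.
So the concatenation has order $h+1$.
\end{proof}

\subsection{Redirecting blocks}\label{sub:redirect}

Consider a call at level $i\ge1$, and assume that calls at level $i-1$ are correct.
For every query $q$, with interval $U$ and index $h$, and every level-$i$ block $B\subseteq U$, we maintain a rank $a$ and a \emph{working matching} $\mu$.
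Write
\[
  g=h+Ka\qquad\text{and}\qquad r_a=\rho_i(h)\,\Gamma^{-1-3a}.
\]
For $a\le k$ we have $r_a\ge\Gamma^2\rho_i(h+1)\ge\Gamma^2s_i$.
We keep the following invariant.
\begin{quote}
The domain of $\mu$ is $B^{+r_a}$, and $\mu$ is $(i-1,g)$-admissible.
If $a>0$, its image lies in a level-$i$ anchor of rank $a$.
For every $\pi$ relevant to a job of $q$, the part $\pi|B^{+r_a}$ is $(i-1,g)$-admissible.
\end{quote}
Initially $a$ is the best rank of $B^{+r_0}$ at level $i$ and index $h$, and $\mu$ is the best surrogate restricted to $B^{+r_a}$.
The invariant then holds by \cref{lem:best}.
Its last part remains true when $a$ grows.

\subparagraph*{Keys.}
Let $\mu'=\mu|B^{+(r_a-s_i)}$ and $\mu''=\mu|B^{+r_{a+1}}$.
Let $B^*$ be a level-$i$ block that contains $\mu(\min B)$, and let $U'=(B^*)^{+r_a/\Gamma^2}$.
We have
\begin{equation}\label{eq:nest}
  \im\mu''\subseteq U'\qquad\text{and}\qquad U'^{+s_i}\subseteq\im\mu'.
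\end{equation}
Indeed, by \cref{lem:stretch} the image of $\mu''$ has length at most $\Gamma r_{a+1}=r_a/\Gamma^2$, while the image of $\mu'$ extends by more than $r_a/\Gamma$ on both sides of $\mu(\min B)$.

The \emph{key} of $(q,B)$ is $z=(U',g+2,a)$.
Many blocks may have the same key, and this is where we save time.
We regard each distinct key as a level-$(i-1)$ query with interval $U'$ and index $g+2$.
To \emph{submit} a pair $(z,W)$, for a level-$i$ window $W$, means to give this query all level-$(i-1)$ windows inside $W$.
There are fewer than $2m$ of them.

Whenever a working matching is set, we perform an $(i-1,g)$-transfer along $\mu'$, the \emph{forward transfer}.
Taking the identity for $\nu$ in \cref{lem:transfer} shows that $\mu'^{-1}$ is then $(i-1,g+2)$-admissible.

\begin{lemma}\label{lem:forward}
Let $\pi$ be relevant to $(q,W)$, let $z$ be the key of $(q,B)$, and suppose that $(z,W)$ is submitted to a recursive call.
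Then $R_z(U')|W$ is non-empty.
Moreover, if $(x,y)$ precedes or equals $(x',y')$ on $\pi|B$, then $(\port y,\port{y'})\in R_z([\mu(x),\mu(x')])$.
\end{lemma}
\begin{proof}
Take a composite of $\mu'^{-1}$ and $\pi|\dom\mu'$ through $(\mu(x),y)$ and $(\mu(x'),y')$.
By the invariant and the forward transfer, it is $(i-1,g+2)$-admissible.
By~\eqref{eq:nest} we can restrict it to $U'^{+s_i}$, which keeps both points.
The image of the restriction lies in $W$, and has length at most $w_{i-1}$ by \cref{lem:stretch}.
So it lies in a level-$(i-1)$ window inside $W$, and the restriction is relevant to a job of $z$.
Both claims now follow from completeness at level $i-1$.
\end{proof}

After a recursive call, all witnesses for $z$ are $(i-1,g+5i-2)$-admissible, and so is $\mu'^{-1}$.
By~\eqref{eq:nest} we may perform an $(i-1,g+5i-2)$-transfer along the subpath $\mu''^{-1}$ of $\mu'^{-1}$, the \emph{backward transfer}.
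\Cref{lem:transfer} then gives the following.

\begin{lemma}\label{lem:backward}
After the backward transfer, every composite of a subpath of $\mu''$ and a subpath of a witness for $z$ is $(i-1,g+5i)$-admissible.
\end{lemma}

\subparagraph*{Promotion.}
Suppose that a recursive call yields a witness $\nu$ for $z$ with domain $U'$, whose image lies in a level-$i$ anchor of rank $a+1$.
To \emph{promote} $z$, we do the following for every $(q,B)$ with key $z$.
We perform the backward transfer, replace $\mu$ by the composite of $\mu''$ and $\nu|\im\mu''$, and increase $a$ by one.
Since $5i\le K$, \cref{lem:backward} shows that the invariant is restored.

\subsection{Reducing the number of jobs}\label{sub:reduce}

A job $(q,W)$ \emph{needs} the pair $(z,W)$ if $z$ is the current key of some $(q,B)$.
It needs at most $p=Zm$ pairs.
We cannot afford to submit all needed pairs, so we first discard jobs and promote keys until few distinct pairs remain.

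We proceed in phases $a=0,\dots,k-1$.
Let $\kappa$ be the number of keys of rank $a$ when phase $a$ starts, and let $\theta=m^{a+1}$.
A \emph{task} is a triple $(q,W,B)$ such that the job $(q,W)$ has not been discarded, the key $z$ of $(q,B)$ has rank $a$, and the pair $(z,W)$ has not yet been submitted in this phase.
The \emph{weight} of a job is its number of tasks.
The \emph{degree} of a key or a pair is the number of tasks that involve it.
While the number $\Phi$ of tasks exceeds $4p\kappa\theta$, we run the following \emph{round}.
\begin{enumerate}
\item Give all keys and pairs load $0$, and go through the jobs.
If a job has a task whose key and pair both have load less than $8$ times their degree, the job selects that pair, and adds its weight to both loads.
\item Submit all selected pairs to one recursive call.
A selected pair $(z,W)$ is \emph{positive} if $R_z(U')|W$ is non-empty.
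Discard every job that needs a selected pair that is not positive.
\item Call a key \emph{dense} if it is in at least $\theta$ positive pairs of this round.
Greedily choose windows such that each dense key forms a positive pair with one of them.
Declare these windows anchors of rank $a+1$, and promote all dense keys.
\end{enumerate}
There are fewer than $t_i$ windows, so the greedy algorithm for hitting sets chooses $O((t_i/m^{a+1})\log n)$ anchors.
A dense key requires $m^{a+1}\le t_i\le2m^{k-1}$, so ranks stay below $k$.
By \cref{lem:forward}, a job with a relevant matching is never discarded.

\begin{lemma}\label{lem:round}
A round leaves at most $17\Phi/18$ tasks.
\end{lemma}
\begin{proof}
A round creates no tasks.
The loads sum to at most $2\Phi$, so the keys and pairs whose load reaches $8$ times their degree have total degree at most $\Phi/4$.
Every task of a job that selects nothing involves one of them.
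These jobs therefore have total weight at most $\Phi/4$.

Let $S$ consist of the dense keys and the positive pairs of all other keys.
Then $|S|\le\kappa\theta$.
Let $x$ be the total degree of $S$.
A task involves at most one element of $S$, and if it involves one it disappears.
So at most $\Phi-x$ tasks remain.

On the other hand, a job that selects a pair and survives has added its weight to an element of $S$.
A load exceeds $8$ times the degree by at most $p$, so these jobs have total weight at most $8x+p|S|\le8x+\Phi/4$.
Hence at most $\min\{\Phi-x,\;\Phi/2+8x\}\le17\Phi/18$ tasks remain.
\end{proof}

\subsection{Answering the queries}

After the last phase, we submit all pairs needed by the surviving jobs to one \emph{final} recursive call.
A query without surviving jobs gets empty relations.
For any other query $q$, let $\Omega_q$ be the union of its surviving windows.
For each of its blocks $B$, we perform the backward transfer.
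If the rank $a$ of $(q,B)$ is positive, we also store the working matching as a surrogate of index $h+1$ and rank $a$, at $B$ and at both neighbors of $B$.
This is valid by the invariant and because $r_a\ge\Gamma^2\rho_i(h+1)$.

To define $R_q(I)$, we cut $I$ into \emph{pieces} at the multiples of $s_i$ in its interior.
A piece $[x,x']$ lies in a block $B\subseteq U$, with working matching $\mu$ and key $z$.
We give the piece the relation
\[
  R_z([\mu(x),\mu(x')])\,|\,\Omega_q
\]
from the final call, and we let $R_q(I)$ be the composition of these relations from left to right.

\begin{lemma}\label{lem:correct}
The relations $R_q(I)$ are planar, complete and sound.
\end{lemma}
\begin{proof}
Planarity is preserved by restriction and composition.
For completeness, let $\pi$ be relevant to $(q,W)$.
This job survives, so $W\subseteq\Omega_q$ and all its pairs are submitted.
Choose points on $\pi$ over the boundaries between the pieces, and apply \cref{lem:forward} to each piece.

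For soundness, a pair in $R_q(I)$ comes from a chain of pairs, one per piece.
For the piece $[x,x']$, compose the subpath of $\mu$ from $(x,\mu(x))$ to $(x',\mu(x'))$ with a witness for its pair.
By \cref{lem:backward}, the result is $(i-1,h+Ka+5i)$-admissible.
Every level-$i$ block $B'$ that meets the piece has $a_i(B',h+5i)\ge a$, because of the surrogates just stored.
So the result is $(i,h+5i)$-admissible.
Now concatenate over all pieces.
A base block meets at most three of them, so by \cref{lem:order} the concatenation is $(i,h+5i+1)$-admissible.
\end{proof}

\subsection{The running time}

\begin{lemma}\label{lem:count}
Suppose that we start with one level-$k$ call with one job.
Then there are at most $2\Gamma^k$ calls in total, and each level-$i$ call has at most $2^{k-i}m^8t_i$ jobs.
\end{lemma}
\begin{proof}
There are only $n^{O(1)}$ possible keys, windows and blocks.
So by \cref{lem:round}, a phase has $O(\log n)$ rounds, and a call makes $O(k\log n)\le\Gamma$ recursive calls.
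This proves the first claim.

It follows that the whole execution creates at most $m\cdot t_i/m^a$ level-$i$ anchors of rank $a$.
A level-$i$ window meets at most $m^2$ level-$i$ blocks.
A key of rank $a$ is determined by $h<G$ and by the block $B^*$, which meets an anchor of rank $a$ if $a>0$, and some window if $a=0$.
Hence $\kappa\le m^4t_i/m^a$ and $\kappa\theta\le m^5t_i$ in every phase.

Consider the pairs of rank $a$ in the final call.
At most $4p\kappa\theta$ of them were not submitted during phase $a$.
The others were positive while their key was not dense, which accounts for at most $\kappa\theta$ pairs per round.
Over all ranks, the final call thus receives at most $m^8t_i$ pairs.
Any other recursive call receives at most one pair per job.
A pair produces fewer than $2m$ jobs and $t_{i-1}=mt_i$, so the second claim follows by induction from $i=k$ downwards.
\end{proof}

We store relations as Alt and Godau~\cite{AG} do.
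The \emph{table} of a planar relation $R$ lists its range, and for each $y$ in its domain the least and the greatest port related to $y$.
This determines $R$, because $y$ is related to every $y'$ of the range between these two ports.
To see this, take $(y_0,y')\in R$, and apply planarity with the least port if $y_0\le y$, and with the greatest port otherwise.

Two tables can be composed in near-linear time.
Range minimum and maximum queries over the common middle ports give the extreme ports, and a sweep over the intervals of these middle ports gives the range.
Restricting a table to an interval $W$ takes time near-linear in the number of its ports inside $W$, after a binary search.
By soundness and~\eqref{eq:cap}, our tables have $O(4^G)$ ports per unit of length.

At the end of a call at level $i\ge1$, we store the table of $R_q(B)$ for every query $q$ and each of its blocks $B$.

\begin{lemma}\label{lem:access}
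After a call, we can compute the table of $R_q(I)|W$, for any interval $W$, in $(|W|+1)m^{O(1)}$ time.
We can compute a witness for a given pair of $R_q(I)$ in $(|I|+s_1)m^{O(1)}$ time.
\end{lemma}
\begin{proof}
At level $0$ we have $|I|\le Zm$, and~\eqref{eq:strip} leaves $(|W|+1)m^{O(1)}$ candidate pairs of ports for the strips.
The quadratic-time algorithms~\cite{AG,EM} test each of them, and find a matching, in $m^{O(1)}$ time.
At higher levels, we restrict the relations of the at most $p$ pieces to $W$ and compose them.
All tables but the first and the last are stored.
We obtain those two recursively, with the same $W$.
The recursion has at most $2^{k+1}\le m$ nodes.

For a witness of $(y,y')$, we compute the tables of the pieces restricted to $[y,y']$.
We find a chain of ports by propagating forward from $y$ and tracing back from $y'$, and then recurse as in the proof of \cref{lem:correct}.
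By \cref{lem:stretch}, the work outside the recursion is $(|I|+s_1)m^{O(1)}$, and the sum of the values $|I|+s_1$ grows by a factor at most $2\Gamma$ per level.
The claim follows since $(2\Gamma)^k\le m$.
\end{proof}

We now add up the work of a level-$i$ call outside its recursive calls.
A job accounts for at most $p$ blocks.
Each block takes part in $O(k)$ transfers and compositions, of $s_im^{O(1)}$ time each.
In each round, a job accounts for at most one test of a pair and one witness.
The stored tables are computed by applying \cref{lem:access} to the components of $\Omega_q$.
In total we spend $w_im^{O(1)}$ time per job.
Since $t_iw_i=N$, \cref{lem:count} bounds the time of all calls together by $Nm^{O(1)}=n^{1+O(1/k)}$.

\begin{theorem}\label{thm:decide}
Given $\delta>0$, in $n^{1+O(1/k)}$ time we can either report that $d_F(P,Q)>\delta$, or find a matching between $P$ and $Q$ of cost $2^{O(k^4)}\delta$.
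\end{theorem}
\begin{proof}
Apply \cref{lem:sync} and construct $X$.
Make a level-$k$ call with a single query $q$, which has interval $[s,2s]$, index $0$ and the window $[0,N]$.
Let $I$ and $[y,y']$ be the parameter intervals of $\hat P$ and $\hat Q$ in $X$.
We test whether $(y,y')\in R_q(I)$.

If $d_F(P,Q)\le\delta$, we extend the matching of \cref{lem:sync} with slope $1$ through the stationary parts of $X$, until its domain is $[0,3s]$.
It still has order $0$, so it is relevant, and the test succeeds by completeness.
Conversely, if the test succeeds, then by~\eqref{eq:cap} a witness matches $\hat P$ to $\hat Q$ at cost at most $4^G\delta'$ in the original scale.
This gives a matching between $P$ and $Q$ of cost at most $(4^G+2)\delta'$.
\end{proof}

It remains to search for $\delta$. Let $\alpha=2^{O(k^4)}$ be the factor in \cref{thm:decide}.
For polygonal curves, Colombe and Fox~\cite{CF} turn any $\alpha$-approximate decision procedure with running time $T\ge n$ into a $2\alpha$-approximation algorithm with running time $O(T\log n)$.

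For step curves we argue directly. Write $\delta^*=d_F(P,Q)$.
Sort the distinct edge lengths together with $0$ and $\infty$.
A binary search with \cref{thm:decide} finds consecutive values $\ell<\ell'$ with $\ell\le\delta^*\le\alpha\ell'$.
Call an edge \emph{long} if its length is at least $\ell'$.
Suppose that $\delta^*<\ell'/3$.
An optimal matching then crosses each long edge simultaneously with an edge of length at least $\ell'-2\delta^*>\ell$, which is long as well.
So the long edges split the curves into equally many runs, and $v\le\delta^*$, where $v$ is the largest distance between the first vertices of corresponding runs.
Whenever there are equally many runs, we also have $\delta^*\le v+2n\ell$, and we report $0$ if $v=\ell=0$.
Otherwise $\delta^*$ lies in $[\ell'/3,\alpha\ell']$ or in $[\max\{v,\ell\},v+2n\ell]$, where we omit a range that is undefined.
Trying $O(\log n)$ values of $\delta$ in these ranges, spaced by factors of $2$, gives a $2\alpha$-approximation.

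For $k<k_0$ we use an exact algorithm. We arrive at our main result.

\begin{theorem}\label{thm:main}
Let $1\le k\le(\log n)^{1/10}$ be an integer.
A deterministic algorithm computes, in $n^{1+O(1/k)}$ time, a $2^{O(k^4)}$-approximation to the \f distance between two polygonal curves with $n$ vertices in $\R^d$, for constant $d$.
The same holds for the discrete \f distance between two sequences of $n$ points in any metric space.
\end{theorem}

\section{A lower bound in metric spaces}\label{sec:lower}

We now show that, in general metric spaces, the factor must grow as the exponent approaches $1$.
We create many separate \emph{lanes} along which the curves could be matched, and hide a gap in each lane.
As in the girth bound for distance oracles~\cite{TZ}, the absence of short cycles keeps the triangle inequality from bridging the gaps.
Lanes are given by increasing functions $f_1,\dots,f_D$.
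A \emph{word} is a composition of the $f_a$ and their inverses.
It is \emph{reduced} if no letter is adjacent to its own inverse.

\begin{lemma}\label{lem:lanes}
There is a constant $C$ such that for all integers $L,D\ge2$ and $n\ge D^{CL^2}$ there are M\"obius maps $f_1,\dots,f_D$ with the following property.
For all distinct reduced words $w,\bar w$ of length at most $L$, and all $x\in[0,n]$,
\[
  |w(x)-x|\le n/100,\qquad |w'(x)-1|\le1/(10L),\qquad |w(x)-\bar w(x)|\ge100L .
\]
\end{lemma}
\begin{proof}
There are at most $S=(3D)^{2L}$ pairs of words.
Let $\gamma=1/(6S+3)$, and let $t$ be a large constant integer times $L^3S^2$.
Let $f_a$ be the M\"obius map of the matrix $t\cdot\mathrm{Id}+M_a$, where $M_a$ has entries in $\{1,\dots,4LS\}$.
We represent inverses by adjugate matrices.

The numerator of $w(x)-\bar w(x)$ has degree at most $2$ in $x$.
Its coefficients are integer polynomials of degree at most $2L$ in the entries of the $M_a$.
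They do not all vanish identically, because $\mathrm{PSL}_2(\R)$ contains a free group of rank $D$.
By the Schwartz--Zippel lemma we can choose the $M_a$ such that all numerators are non-zero.

The numerators have at most $2S$ complex roots in total.
So some interval $I\subseteq[0,1]$ of length $\gamma$ has distance at least $\gamma$ to all roots.
On $I$, each numerator has absolute value at least $\gamma^2$, since its leading coefficient is an integer.
The matrix of $w$, divided by $t^{|w|}$, differs from the identity by $O(L^2S/t)$ in each entry.
Hence on $I$ we have $|w(x)-x|\le\gamma/100$, $|w'(x)-1|\le1/(10L)$ and $|w(x)-\bar w(x)|\ge\gamma^2/(4t^{2L})=D^{-O(L^2)}$.
Rescaling $I$ to $[0,n]$ proves the lemma.
\end{proof}

Fix an integer $\alpha\ge1$, and let $n$ be large.
Put $L=3\alpha+1$ and $D=\lfloor n^{1/(CL^2)}\rfloor$.
Take two copies of the interval $[0,n]$, with the usual lengths.
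Their integer points are the vertices of $P$ and of $Q$.
We join $x$ in the first copy to $y$ in the second by an edge of length $1$ if $x,y\le n/10$, if $x,y\ge9n/10$, or if $y=f_a(x)$.
An edge of the last kind is a \emph{rung} of lane $a$.

Choose $M=\Theta(n/L)$ disjoint \emph{slots} of length $10L$ in $[0.4n,0.6n]$.
An instance is given by a $D\times M$ matrix of bits.
If bit $(a,j)$ is set, we delete the rungs of lane $a$ whose end $x$ lies in slot $j$.
The distance between two points is the infimum length of a walk between them, capped at $L$.

\begin{lemma}\label{lem:instance}
If some row of the matrix is zero, then the discrete \f distance is at most $3$, and otherwise it is $L$.
The distance between two vertices is determined by at most $2L$ bits, whose positions depend only on the two vertices.
\end{lemma}
\begin{proof}
If row $a$ is zero, we match $\lfloor x\rfloor$ to $\lfloor f_a(x)\rfloor$ for $x\in[n/20,19n/20]$, at cost at most $3$.
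The edges near the ends complete the matching.

Consider a walk of length less than $L$ that starts at a coordinate $x\in[0.3n,0.7n]$.
Let $y$ be its current coordinate, and $w$ the reduced word of the rungs used so far.
The value $w^{-1}(y)$ is unchanged by a rung, and otherwise moves at most $1.1$ times as fast as $y$.
Therefore
\begin{equation}\label{eq:walk}
  |y-w(x)|\le2L
\end{equation}
throughout the walk.
In particular, the walk stays within $n/100+2L$ of $x$, and never reaches the edges near the ends.
By \cref{lem:lanes}, $x$ and $y$ determine $w$.

Suppose that no row is zero, but that some matching has cost less than $L$.
Each matched pair of vertices $(x,y)$ with $x\in[0.3n,0.7n]$ determines a word.
Consecutive pairs determine the same word $w$, since distinct words are $100L$ apart.
This word has odd length, and the letter applied first is some $f_a$.
Take a vertex $x$ within distance $1$ of the center of a deleted slot of lane $a$, and a walk of length less than $L$ from $x$ to a vertex matched to it.
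At the last moment at which its reduced word is empty, the walk takes a rung of lane $a$ from the first copy.
By~\eqref{eq:walk} this rung was deleted, which is a contradiction.

For the last claim, consider two vertices with coordinates $x$ and $y$.
A walk of length less than $L$ that uses a rung in a slot stays inside $[0.3n,0.7n]$.
So no bit matters unless $x$ lies in this interval.
If it does, all such walks from $x$ to $y$ have the same reduced word $w$.
Suppose that a walk takes a rung, moves a distance $u<L$, and returns by a rung of the same lane.
We can replace this detour by a direct move of length at most $u+u/(10L)<u+2$.
So only walks whose rungs spell exactly $w$ matter.
By~\eqref{eq:walk}, each of their fewer than $L$ rungs is confined to a known lane and a known interval of length $4L$, which meets at most two slots.
\end{proof}

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that the following holds for every fixed integer $\alpha\ge1$.
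Any randomized algorithm that, with probability at least $2/3$, computes an $\alpha$-approximation to the discrete \f distance between two sequences of $n$ points in a metric space makes $\Omega(n^{1+c/\alpha^2})$ distance queries in the worst case.
\end{theorem}
\begin{proof}
Draw a matrix by setting one uniformly random bit in each row.
Obtain a second matrix by clearing a uniformly random row.
By \cref{lem:instance}, the algorithm distinguishes the two instances, and each of its queries can be answered by reading $2L$ bits.

Suppose that at most $DM/100$ bits are read, and consider the run on the first matrix.
At most $D/10$ rows receive more than $M/10$ reads.
The set bit of a given row is among the first $M/10$ bits read in that row with probability at most $1/10$.
So the bit in which the matrices differ is read with probability at most $1/5$.
If it is not read, the two runs agree.
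But their probabilities of reporting a small distance must differ by at least $1/3$, a contradiction.
Hence the algorithm makes $\Omega(DM/L)=\Omega(nD/L^2)$ queries.
\end{proof}

\section{Concluding remarks}

By letting recursive calls inherit surrogates, we lowered the approximation factor achievable in $O(n^{1+\eps})$ time from doubly exponential in $1/\eps$ to $2^{O(1/\eps^4)}$.
For the discrete distance in general metric spaces, the best possible factor now lies between $\Omega(\eps^{-1/2})$ and this bound.

Two questions remain open.
The first is whether a factor polynomial in $1/\eps$ is possible.
Every promotion multiplies the local threshold, and one place can be promoted on each of the $k$ levels, so this appears to need a new idea.
The second is whether an absolute constant factor is possible in $n^{1+o(1)}$ time in fixed dimension.
By \cref{thm:lower}, such an algorithm for the discrete distance would have to use more about the space than the triangle inequality.

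\begin{thebibliography}{99}
\bibitem{AG} H.~Alt and M.~Godau. Computing the Fr\'echet distance between two polygonal curves. \emph{Int. J. Comput. Geom. Appl.}, 5:75--91, 1995.
\bibitem{Bri} K.~Bringmann. Why walking the dog takes time: Fr\'echet distance has no strongly subquadratic algorithms unless SETH fails. In \emph{Proc. FOCS}, 2014.
\bibitem{BM} K.~Bringmann and W.~Mulzer. Approximability of the discrete Fr\'echet distance. \emph{J. Comput. Geom.}, 7(2):46--76, 2016.
\bibitem{BOS} K.~Buchin, T.~Ophelders, and B.~Speckmann. SETH says: Weak Fr\'echet distance is faster, but only if it is continuous and in one dimension. In \emph{Proc. SODA}, 2019.
\bibitem{CDGKS} D.~Chakraborty, D.~Das, E.~Goldenberg, M.~Kouck\'y, and M.~Saks. Approximating edit distance within constant factor in truly sub-quadratic time. In \emph{Proc. FOCS}, 2018.
\bibitem{CR} T.~M.~Chan and Z.~Rahmati. An improved approximation algorithm for the discrete Fr\'echet distance. \emph{Inf. Process. Lett.}, 138:72--74, 2018.
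\bibitem{CHZ} S.-W.~Cheng, H.~Huang, and S.~Zhang. Constant approximation of Fr\'echet distance in strongly subquadratic time. In \emph{Proc. STOC}, 2025. arXiv:2503.12746.
\bibitem{CF} C.~Colombe and K.~Fox. Approximating the (continuous) Fr\'echet distance. In \emph{Proc. SoCG}, 2021. arXiv:2007.07994.
\bibitem{EM} T.~Eiter and H.~Mannila. Computing discrete Fr\'echet distance. Technical Report CD-TR 94/64, TU Vienna, 1994.
\bibitem{HKOS} T.~van der Horst, M.~van Kreveld, T.~Ophelders, and B.~Speckmann. Faster Fr\'echet distance approximation through truncated smoothing. arXiv:2401.14815.
\bibitem{HO} T.~van der Horst and T.~Ophelders. A strongly-subquadratic $(3+\eps)$-approximation for the Fr\'echet distance for paths in metric spaces. arXiv:2607.08893, 2026.
\bibitem{HWZ} H.~Huang, Z.~Wang, and S.~Zhang. Constant approximation of Fr\'echet distance in near-linear time. arXiv:2611.00240, 2026.
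\bibitem{Katz} M.~J.~Katz. A simple bootstrap for constant-factor approximation of the discrete Fr\'echet distance. arXiv:2612.01803, 2026.
\bibitem{LW} L.~Liu and J.~Wang. $(5+\epsilon)$-approximation of Fr\'echet distance in strongly subquadratic time. arXiv:2607.06864, 2026.
\bibitem{TZ} M.~Thorup and U.~Zwick. Approximate distance oracles. \emph{J. ACM}, 52(1):1--24, 2005.
\end{thebibliography}

\end{document}
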